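\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Positive Landau-Ginzburg models and Grassmannians]{Fukaya-Seidel categories of positive Landau-Ginzburg models and coherent sheaves on Grassmannians}
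\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study tame potentials $W : U \to \C$ which restrict, on an open torus of $U$, to a Laurent polynomial with positive coefficients and reflexive Newton polytope. The thimbles obtained by rotating the positive real locus are shown to determine a Gorenstein Fano variety $X$, whose perfect complexes embed in the Fukaya-Seidel category $\cF(W)$. If $X$ is smooth, its derived category is a direct summand of $\cF(W)$. For the Marsh-Rietsch potential we identify $X$ and prove homological mirror symmetry $\cF(W) \cong D^b(\Gr(k,n))$ for all Grassmannians.
\end{abstract}

\maketitle

\section{Introduction}

Homological mirror symmetry assigns to a Fano variety $X$ a potential $W : U \to \C$, and predicts that the Fukaya-Seidel category $\cF(W)$, built from the vanishing cycles of $W$, is equivalent to the derived category $D^b(X)$ of coherent sheaves. For toric varieties this is now a theorem in several models of the Fukaya category \cite{abouzaid09, kuwagaki, gps, hh}, and it is known for large classes of rational surfaces \cite{ako, hk, simeonov}. Much less is known for non-toric varieties of higher dimension.

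The first test case is the Grassmannian. Its mirror was constructed by Rietsch \cite{rietsch} and written in Pl\"ucker coordinates by Marsh and Rietsch \cite{mr}. It recovers the quantum connection \cite{mr, lt} and the toric degenerations \cite{rw} of the Grassmannian. The Floer-theoretic work on this pair that we know of \cite{castronovo, hkl, yy} concerns the opposite direction of mirror symmetry, in which the Grassmannian is the symplectic manifold. We know of no earlier computation of the Fukaya-Seidel category of the mirror for general $k$ and $n$.

Our starting point is Kerr's proof of mirror symmetry for elementary birational cobordisms \cite{kerr}. That paper belongs to a program \cite{dkk} whose aim is to compute $\cF(W)$ itself, first for toric stacks and then beyond them. Two of its features are used here. The relevant thimbles $L_j$ are all obtained from a single one by rotating the base, and their morphisms form a graded algebra. Moreover, in dimension one, they become straight lines in a logarithmic coordinate. We show that both features persist in every dimension, and on varieties $U$ which are not tori.

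We call a tame potential \textbf{positive} if $U$ contains a torus on which $W$ is a Laurent polynomial with positive coefficients and reflexive Newton polytope (see Definition~\ref{def:positive}). The positive real locus of the torus is then a thimble $L_0$. Our first main result, Theorem~\ref{thm:Amodel}, states that $R = \bigoplus_{j \geq 0} \Hom(L_0, L_j)$ is the homogeneous coordinate ring of a Gorenstein Fano variety $X$, and that there is a fully faithful functor
\begin{align*}
\Perf(X) \longrightarrow \cF(W), \qquad \cO(j) \longmapsto L_j .
\end{align*}
If $X$ is smooth, the image is an orthogonal direct summand, and it is everything when $W$ has the expected number of critical points. We do not know in general when $X$ is smooth. For the Marsh-Rietsch potential $W_{k,n}$ we determine $X$ and obtain our second main result, Theorem~\ref{thm:grass}:
\begin{align*}
\cF(W_{k,n}) \cong D^b(\Gr(k,n)).
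\end{align*}
As in \cite{kerr}, the left hand side is Seidel's category of twisted complexes of vanishing cycles, formed for the algebraic potential itself.

The proof filters Floer theory by the intersection number with the complement of the torus. The leading part is the Floer theory of linear Lagrangians, which Abouzaid used for toric varieties \cite{abouzaid06} and Fukaya for abelian varieties \cite{fukaya}. Filtrations of this kind are familiar from relative Fukaya categories \cite{sheridan} and from Pascaleff's computation for the plane \cite{pascaleff}, and the resulting bases are those predicted in \cite{gs}. We never count the discs which leave the torus. Instead, complex conjugation shows that $R$ is commutative. One explicit higher product, of the kind studied in \cite{polishchuk}, shows that Koszul complexes are acyclic. For the Grassmannian, cyclic symmetry then forces the Pl\"ucker relations.

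The paper is organized as follows. Section~\ref{sec:B} gives a criterion for recognizing $D^b(X)$ and a characterization of the Pl\"ucker algebra. In Section~\ref{sec:FS} we recall what is needed from \cite{seidel}, and the main theorems are stated in Section~\ref{sec:positive}. Linear models for the thimbles are constructed in Section~\ref{sec:linear} and their leading order Floer theory is computed in Section~\ref{sec:leading}. Theorem~\ref{thm:Amodel} is proved in Section~\ref{sec:proof} and Theorem~\ref{thm:grass} in Section~\ref{sec:grass}. All categories are linear over $\C$.

\section{$B$-model} \label{sec:B}

\subsection{Categorical preliminaries}
Let $R$ be a finitely generated commutative graded algebra with $R_0 = \C$. Assume that $R_1$ generates an ideal of finite codimension, so that $\cO(1)$ is an ample line bundle on $X = \Proj R$. Let $\cF$ be a pretriangulated $A_\infty$-category with a full exceptional collection. Its homotopy category is Ext-finite and split closed, and has a Serre functor $\mathbb{S}$. Suppose we are given objects $L_j$, $j \in \Z$, with
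\begin{align} \label{eq:ring}
\Hom^*(L_i, L_j) = R_{j - i} \quad \textnormal{for } i \leq j,
\end{align}
concentrated in degree zero and compatibly with composition. The directed subcategory on the $L_j$ is formal for degree reasons. We therefore obtain an exact functor $\Phi$ from perfect complexes of graded $R$-modules to $\cF$, with $\Phi(R(j)) = L_j$.

\begin{proposition} \label{prop:recognition}
Suppose that every $L_j$ lies in the thick subcategory generated by the $L_i$ with $i < j$.
\begin{enumerate}[label=(\roman*)]
\item The functor $\Phi$ induces a fully faithful functor $\Perf(X) \to \cF$.
\item If $X$ is smooth and $\mathbb{S}$ permutes the $L_j$ up to shift, then $\cF$ is an orthogonal sum $D^b(X) \oplus \mathcal{N}$. Each summand is generated by those members of a given full exceptional collection which lie in it. In particular, $\mathcal{N} = 0$ if $\rk K_0(\cF) \leq \rk K_0(X)$.
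\end{enumerate}
\end{proposition}

\begin{proof}
For a perfect complex $M$ and $i \ll 0$, equation~\eqref{eq:ring} gives $\Hom^*(L_i, \Phi M) = H^*(M)_{-i}$. By hypothesis, the $L_i$ with $i \ll 0$ split generate all the others. So if $H^*(M)$ has finite length, then $\Hom^*(L_i, \Phi M) = 0$ for all $i$, and $\Phi M = 0$. The quotient by such complexes has split closure $\Perf(X)$ \cite{neeman}, and $\Phi$ descends to it. The resulting functor is bijective on $\Hom^*(\cO(i), \cO(j))$ for $i \ll j$, by Serre vanishing. Since the $\cO(i)$ with $i \ll 0$ split generate $\Perf(X)$, this proves (i).

If $X$ is smooth then $D^b(X)$ is saturated \cite{bvdb}, hence admissible in $\cF$. It is preserved by $\mathbb{S}$, so its left and right orthogonals coincide. This gives the orthogonal sum. An exceptional object is indecomposable and lies in one summand, and the remaining assertions follow.
\end{proof}

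\subsection{The Pl\"ucker algebra}
Fix $2 \leq k \leq n - 2$. We write $Sab$ for $S \cup \{a, b\}$. The next theorem says that the coefficients in the three-term Pl\"ucker relations do not matter, provided that none of them vanishes.

\begin{theorem} \label{thm:Bmodel}
Let $R$ be a commutative graded domain of dimension $k(n-k) + 1$, generated by non-zero elements $r_I \in R_1$ indexed by the $k$-subsets of $\{1, \ldots, n\}$. Suppose that for every $(k-2)$-subset $S$ and every four further indices $a, b, c, e$, the products
\begin{align} \label{eq:three}
r_{Sab} \, r_{Sce}, \qquad r_{Sac} \, r_{Sbe}, \qquad r_{Sae} \, r_{Sbc}
\end{align}
satisfy a linear relation with three non-zero coefficients. Then $R$ is isomorphic to the homogeneous coordinate ring of $\Gr(k,n)$.
\end{theorem}

\begin{proof}
Let $I_0 = \{1, \ldots, k\}$. For $\alpha \subset I_0$ and a set $\beta$ of the same size in the complement of $I_0$, put $y_{\alpha | \beta} = r_{(I_0 \setminus \alpha) \cup \beta} / r_{I_0}$. For distinct $a, a' \in \alpha$ and $b, b' \in \beta$, the hypothesis gives non-zero constants $\lambda, \lambda'$ with
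\begin{align} \label{eq:dodgson}
y_{\alpha | \beta} \, y_{\alpha \setminus aa' | \beta \setminus bb'} = \lambda \, y_{\alpha \setminus a | \beta \setminus b} \, y_{\alpha \setminus a' | \beta \setminus b'} + \lambda' \, y_{\alpha \setminus a | \beta \setminus b'} \, y_{\alpha \setminus a' | \beta \setminus b} .
\end{align}
By induction on $|\alpha|$, the $k(n-k)$ elements $y_{ab} := y_{a|b}$ generate the function field of $\Proj R$. They are therefore algebraically independent. It suffices to rescale them so that each $y_{\alpha|\beta}$ is a multiple of the minor $\Delta_{\alpha|\beta}$ of the matrix $(y_{ab})$.

By \eqref{eq:dodgson}, $y_{aa'|bb'}$ is a multiple of $y_{ab} y_{a'b'} - \mu(aa'; bb') \, y_{ab'} y_{a'b}$, where $\mu(aa';bb')$ is non-zero and is inverted by exchanging either pair of indices. We set $\mu = 1$ when an index is repeated. Apply the hypothesis to $S = I_0 \setminus \{a, a'\}$ and the indices $a, b, b', b''$. Write $M = y_{ab} y_{a'b'} y_{a'b''}$, and let $M'$ and $M''$ be the analogous monomials containing $y_{ab'}$ and $y_{ab''}$. We find that
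\begin{align*}
M - \mu(aa'; bb') M', \qquad M' - \mu(aa'; b'b'') M'', \qquad M - \mu(aa'; bb'') M''
\end{align*}
are linearly dependent. Thus $\mu(aa'; bb'') = \mu(aa'; bb') \mu(aa'; b'b'')$. Exchanging the roles of rows and columns gives the same identity in the first pair of indices. Fixing $a_0, b_0$ and setting $t_{ab} = \mu(aa_0; bb_0)$, we obtain $\mu(aa'; bb') = t_{ab} t_{a'b'} / (t_{ab'} t_{a'b})$. After replacing $y_{ab}$ by $y_{ab} / t_{ab}$, the assertion holds for $|\alpha| = 2$.

Now let $|\alpha| \geq 3$ and assume the assertion for smaller sets. Minors of a generic matrix are irreducible, and distinct minors are coprime. Two different instances of \eqref{eq:dodgson} therefore show that $y_{\alpha|\beta}$ is a polynomial. Subtracting a multiple of the Desnanot-Jacobi identity from \eqref{eq:dodgson} gives constants $\lambda_1, \lambda_2$ with
\begin{align*}
(y_{\alpha|\beta} - \lambda_1 \Delta_{\alpha|\beta}) \, \Delta_{\alpha \setminus aa' | \beta \setminus bb'} = \lambda_2 \, \Delta_{\alpha \setminus a | \beta \setminus b'} \, \Delta_{\alpha \setminus a' | \beta \setminus b}.
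\end{align*}
The minor on the left divides neither minor on the right. Hence $\lambda_2 = 0$, which completes the induction.
\end{proof}

\section{$A$-model} \label{sec:A}

\subsection{Fukaya-Seidel categories of tame potentials} \label{sec:FS}
Let $U$ be a smooth closed subvariety of a complex affine space, of dimension $d \geq 2$, with a nowhere vanishing algebraic $d$-form $\Omega$. Write $\psi$ for the restriction of $\| \cdot \|^2$ to $U$.

\begin{definition}
A regular function $W : U \to \C$ is \textbf{tame} if its critical points are non-degenerate and $\psi \, \| dW \|^2$ is bounded below by a positive constant outside a compact set.
\end{definition}

The second condition is Malgrange's. A strictly plurisubharmonic function on $U$ will be called an \textbf{admissible K\"ahler potential} if it differs from $\psi$ by a constant outside a compact set. These functions form a convex set, and each defines an exact symplectic form.

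\begin{lemma} \label{lem:tame}
Let $W$ be tame and fix an admissible K\"ahler potential. Then parallel transport is defined along every path which avoids the critical values. For every $\rho > 0$, the fibers over $\{|W| \leq \rho\}$ are transverse to all sufficiently high level sets of $\psi$.
\end{lemma}

\begin{proof}
Outside a compact set, the horizontal lift of a unit vector has length $O(\sqrt{\psi})$, so $\log \psi$ has bounded derivative along it. This proves the first statement. If the second fails, curve selection gives a semialgebraic arc going to infinity on which $|W| \leq \rho$ and $\partial \psi = \lambda \, dW$. Tameness gives $\lambda = O(\psi)$, so $|d \log \psi| = O(|dW|)$ along the arc. This is impossible, since a bounded semialgebraic arc in $\C$ has finite length.
\end{proof}

Take $\rho$ larger than the modulus of every critical value. By Lemma~\ref{lem:tame}, $W$ restricts to a Lefschetz fibration on $\{\psi \leq C, |W| \leq \rho\}$ for all large $C$. After the usual flattening of the connection near the horizontal boundary, the theory of \cite{seidel} applies to it (compare \cite[Section~6]{suspending}). The maximum principle for $\psi$ keeps all holomorphic curves used below away from that boundary. Critical points with the same value are separated by a small perturbation. The \textbf{Fukaya-Seidel category} $\cF(W)$ is the category of twisted complexes over the directed category of a distinguished basis of vanishing cycles in $W^{-1}(\rho)$, graded using $\Omega$.

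We will compute in the total space. By a \textbf{disc} we mean a Lagrangian closed ball $\Lambda \subset U$ such that $|W| < \rho$ on its interior and $W$ fibers a collar of $\partial \Lambda$ over an arc ending transversely on the circle of radius $\rho$. The point $W(\partial \Lambda)$ is its \textbf{end}. Thimbles are discs, and $\rho$ may always be increased by parallel transport. A \textbf{configuration} is a sequence of graded discs $\Lambda_0, \ldots, \Lambda_l$ whose ends are distinct and in clockwise order.

A configuration defines a directed $A_\infty$-category. Its morphisms are $CF^*(\Lambda_a, \Lambda_b)$ for $a < b$, and its operations count holomorphic polygons $u$ in $U$. We keep the complex structure standard near the ends and near infinity. Then polygons do not enter the collars. Indeed, on an annulus over which the discs lie above disjoint arcs, $W \circ u$ has degree zero on the complement of the arcs, so it misses the annulus by the open mapping theorem. We use the following standard facts \cite[Sections~17 and 18]{seidel}.

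\begin{enumerate}[label=(F\arabic*)]
\item \label{F1} Every vanishing path defines an exceptional object of $\cF(W)$. A distinguished basis gives a full exceptional collection, and Hurwitz moves act by mutations. Consequently \cite{bondal}, dragging the end of a path once around the circle changes its object by $\mathbb{S}^{\pm 1}$, up to shift.
\item \label{F2} Suppose that the ends of a configuration have decreasing arguments in $(-\pi, \pi)$, and that each disc is isotopic, through discs whose ends avoid $-\rho$, to a thimble ending at $\rho$. Then the directed category of the configuration is quasi-isomorphic to the directed subcategory of $\cF(W)$ on these thimbles.
\item \label{F3} Isotopies of configurations and deformations of the admissible K\"ahler potential induce quasi-isomorphisms, given by continuation maps and compatible with \ref{F2}. The equivalence obtained by moving the base point along the circle is given by an isotopy which drags all the ends with it.
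\end{enumerate}

In \cite{seidel}, morphisms between thimbles are the invariant parts of the Floer complexes of their doubles, in the double cover of $U$ branched along the reference fiber. To obtain the form \ref{F2}, one prolongs the discs to the base point along disjoint arcs. For the stated order, the intersection points of the doubles in the branch fiber are anti-invariant, and the open mapping argument keeps polygons with the remaining corners in one sheet.

We will also use that an anti-symplectic map $\kappa$ with $\kappa^* \Omega = \bar{\Omega}$ induces isomorphisms $HF^*(\Lambda, \Lambda') \cong HF^*(\kappa \Lambda', \kappa \Lambda)$. They commute with continuation maps and reverse the product of degree zero classes, up to a universal sign; see \cite{sheridan, solomon}.

\subsection{Positive LG models} \label{sec:positive}
We now introduce our class of potentials and state the main theorems.

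\begin{definition} \label{def:positive}
Let $U$ and the tame function $W$ be defined over $\R$. We say that $W$ is \textbf{positive of index} $n$ if the following hold.
\begin{enumerate}[label=(\roman*)]
\item There is a real regular function $f$ on $U$ such that $\TT = \{f \neq 0\}$ is a split torus, with coordinates $z_1, \ldots, z_d$, and $\Omega|_\TT = \bigwedge_i dz_i / z_i$.
\item $W|_\TT = \sum_{a \in \cA} c_a z^a$ with all $c_a > 0$.
\item There is $\gamma \in \Z^d$ with $\langle a, \gamma \rangle \equiv 1 \pmod{n}$ for all $a \in \cA$, such that multiplication by $\zeta = \exp(2 \pi i \gamma / n)$ extends to an automorphism of $U$ preserving $\psi$.
\item Setting $\ell_a(y) = \langle a, y \rangle + (1 - \langle a, \gamma \rangle)/n$, the set
\begin{align*}
P = \{ y \in \R^d : \ell_a(y) \geq 0 \textnormal{ for all } a \in \cA \}
\end{align*}
is a lattice polytope.
\end{enumerate}
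\end{definition}

One may always take $n = 1$ and $\gamma = 0$. Then (iii) is vacuous and (iv) says that the Newton polytope is reflexive. In general, the $\ell_a$ are integral affine functions which take the value $1/n$ at the point $y_0 = \gamma / n$. We write $R_P$ for the semigroup ring whose degree $j$ part has the lattice points of $jP$ as a basis. It is normal and Gorenstein, and its canonical module $\omega_P \cong R_P(-n)$ is spanned by the interior lattice points \cite[Section~6.3]{bh}.

Let $\kappa$ denote complex conjugation. From now on, K\"ahler potentials are invariant under $\kappa$ and $\zeta$. The locus $\R_{>0}^d \subset \TT$ is then Lagrangian. On it, $W$ is real and proper, and is strictly convex in logarithmic coordinates. So this locus is the thimble of the minimum of $W$ along the positive real axis. If the axis meets other critical values, we make small detours around them; this only changes the Lagrangian by an isotopy, because it avoids the corresponding critical points. Let $L_0 \in \cF(W)$ be the resulting object.

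We have $W \circ \zeta = e^{2 \pi i / n} W$. Applying $\zeta$, and then moving the base point back clockwise through the angle $2\pi/n$, defines an autoequivalence $\tau$ of $\cF(W)$. Put
\begin{align*}
L_j = \tau^j L_0, \qquad R = \bigoplus_{j \geq 0} \Hom^*(L_0, L_j).
\end{align*}
By \ref{F3}, the graded ring $R$ does not depend on the K\"ahler potential.

\begin{theorem} \label{thm:Amodel}
Let $W$ be positive of index $n$.
\begin{enumerate}[label=(\roman*)]
\item The ring $R$ lies in cohomological degree zero, is commutative, and has a flat degeneration to $R_P$. In particular, $X = \Proj R$ is a normal Gorenstein Fano variety with canonical bundle $\cO(-n)$.
\item There is a fully faithful functor $\Perf(X) \to \cF(W)$ taking $\cO(j)$ to $L_j$. Its image is preserved by the Serre functor.
\item If $X$ is smooth, then $D^b(X)$ is an orthogonal direct summand of $\cF(W)$, and has a full exceptional collection of thimbles. If moreover $W$ has at most $\rk K_0(X)$ critical points, then $\cF(W) \cong D^b(X)$.
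\end{enumerate}
\end{theorem}

Our main example is the following. Let $p_I$ be the Pl\"ucker coordinates on $\Gr(k,n)$. For $s \in \Z/n$, write $p_s$ and $p_s^+$ for those indexed by $\{s+1, \ldots, s+k\}$ and $\{s+1, \ldots, s+k-1, s+k+1\}$. The Marsh-Rietsch mirror \cite{mr}, at $q = 1$, is
\begin{align*}
U = \Gr(k,n) \setminus \Big\{ \prod_s p_s = 0 \Big\}, \qquad W_{k,n} = \sum_{s \in \Z/n} \frac{p_s^+}{p_s}.
\end{align*}

\begin{theorem} \label{thm:grass}
For $2 \leq k \leq n - 2$, the potential $W_{k,n}$ is positive of index $n$, and there is an equivalence $D^b(\Gr(k,n)) \cong \cF(W_{k,n})$ taking $\cO(j)$ to $L_j$.
\end{theorem}

The remaining Grassmannians are projective spaces, which are covered by \cite{kerr}.

\subsection{Linear thimbles} \label{sec:linear}
Until Section~\ref{sec:grass}, $W$ is an arbitrary positive potential. Write $\log z = x + i \theta$ on $\TT$. The unit $f|_\TT$ is a multiple of a monomial, and we write $\nu : \Z^d \to \Z$ for pairing with its exponent. Thus $\nu(m)$ is the winding number of $f$ along a loop of class $m \in H_1(\TT) = \Z^d$. We first flatten the metric.

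\begin{lemma} \label{lem:flat}
For every compact set $Z \subset \TT$ there is an admissible K\"ahler potential, invariant under $\kappa$ and $\zeta$, whose symplectic form near $Z$ is a constant multiple of $\sum dx_i \wedge d\theta_i$.
\end{lemma}

\begin{proof}
Choose $C > \max_Z \psi$ and $0 < C' < \min_Z |f|$. The set $B = \{\psi \leq C + 1, \ |f| \geq C'\}$ is compact in $\TT$. For every $\lambda_1$, the function $\varphi_1 = |x|^2 + \lambda_1 \log |f|$ is a potential for the flat form. For $\lambda_1$ large, its minimum on $Z$ exceeds its maximum on $B \cap \{|f| = C'\}$ by more than $C + 1$. We can then choose $\lambda_2$ so that $\varphi_2 = \psi + \lambda_2$ is less than $\varphi_1$ on $Z$ and greater than $\varphi_1$ on $B \cap \{|f| = C'\}$. For $\lambda_3$ large, $\varphi_3 = \lambda_3 (\psi - C)$ is less than $\varphi_1$ on $Z$, and exceeds both $\varphi_2$ and $\max_B \varphi_1$ where $\psi \geq C + 1$. Take a regularized maximum of the three functions, omitting $\varphi_1$ outside $B$, and divide by $\lambda_3$.
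\end{proof}

Fix an integer $N$. We will take $\eta > 0$ small in terms of $N$, and then $t$ large. Set
\begin{align*}
g(x) = \log \sum_{a} c_a e^{\langle a, x \rangle}, \qquad t_1 = (1 + \eta) t, \qquad \rho = e^{t_1}.
\end{align*}
The function $g$ is convex, and differs from $\max_a \langle a, x \rangle$ by a bounded amount. Apply Lemma~\ref{lem:flat} to $Z = \{g \leq t_1 + 4\}$. Graphs $\theta = \nabla h(x)$ are then Lagrangian in $Z$.

For $j \in \Z$, a real number $s$ with $|s| \leq 2N$, and a vector $b$ with $|b| \leq 1/t$, consider the affine graph
\begin{align} \label{eq:affine}
\theta = \Theta(x) = \frac{2 \pi j}{n} \gamma - \epsilon x + b, \qquad \epsilon = \frac{2 \pi s}{n t}.
\end{align}
When $d = 1$, these are the straight paths of \cite{kerr}. They lie only approximately over curves in the base, and we correct this in a collar.

\begin{lemma} \label{lem:collar}
For $t$ large there is a function $h$ on $\{|g - t_1| \leq 3\}$, with $C^2$-norm $O(1/t)$, such that $W$ fibers the graph of $\Theta + \nabla h$ over the spiral $\exp(2 \pi i j / n + (1 - i \epsilon) \R)$. It depends smoothly on $(s, b)$, is independent of $j$, and changes sign with $(s,b)$.
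\end{lemma}

\begin{proof}
The numbers $\pi_a = c_a e^{\langle a, x \rangle - g}$ are positive and sum to one. At the point with $\theta = \Theta(x) + \beta$ we have
\begin{align} \label{eq:logW}
\begin{split}
\log W & = \frac{2 \pi i j}{n} + (1 - i \epsilon) g(x) + E(x, b + \beta, \epsilon), \\
E(x, \beta, \epsilon) & = \log \sum_a \pi_a \, (\pi_a / c_a)^{-i \epsilon} e^{i \langle a, \beta \rangle}.
\end{split}
\end{align}
Since $\nabla g = \sum \pi_a a$ and $\nabla \log \pi_a = a - \nabla g$, all derivatives of $g$ of positive order are bounded. As $\pi_a |\log \pi_a|^l$ is bounded for each $l$, all derivatives of $E$ are bounded uniformly in $x$ for small $(\beta, \epsilon)$. Moreover $E = i \langle \nabla g, \beta \rangle + O(|\epsilon| + |\beta|^2)$. Convexity and the linear growth of $g$ bound $|\nabla g|$ from below outside a compact set.

The graph lies over the spiral precisely when
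\begin{align*}
\Im \big( (1 + i \epsilon) \, E(x, b + \nabla h, \epsilon) \big) = 0.
\end{align*}
This first order equation is a small perturbation of $\langle \nabla g, \nabla h \rangle = 0$. It is non-characteristic along $\{g = t_1\}$, with constants independent of $t$. The method of characteristics gives a unique small solution with $h = 0$ on $\{g = t_1\}$, and this solution has $C^2$-norm $O(|\epsilon| + |b|)$. By \eqref{eq:logW}, $\log |W|$ has no critical point on the graph. The symmetry follows from uniqueness.
\end{proof}

Let $\chi$ be a fixed cutoff function of $g - t_1$, equal to one on $[-2, 2]$ and supported in $(-3, 3)$. Define $\Lambda_{j,s}$ to be the part of the graph of $\Theta + \nabla (\chi h)$ on which $|W| \leq \rho$. It is a disc. We take $b = 0$, except that small generic values of $b$ are used to remove triple intersections. With $b = 0$,
\begin{align} \label{eq:symmetries}
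\zeta \Lambda_{j,s} = \Lambda_{j+1, s}, \qquad \kappa \Lambda_{j,s} = \Lambda_{-j,-s}.
\end{align}
The disc $\Lambda_{0,0}$ is the positive real locus, and its grading is transported to all the others. By \eqref{eq:logW}, where $|g - t_1| \leq 4$ we have
\begin{align} \label{eq:angle}
\arg W = \frac{2 \pi}{n} \big( j - s (1 + \eta) \big) + O(1/t).
\end{align}
So increasing $s$ drags the end clockwise. It follows that $\Lambda_{j,j}$ represents $L_j$ in the sense of \ref{F2} for $|j| \leq N$, and we denote it by $L_j$ as well. The disc $T = \Lambda_{0, -\delta}$, where $\delta = 1/4$, is a second representative of $L_0$.

In the coordinate $y = (\gamma - x/t)/n$, equation~\eqref{eq:affine} with $b = 0$ reads
\begin{align} \label{eq:ycoord}
\Theta = 2 \pi \big( s y + (j - s) y_0 \big).
\end{align}
At an intersection point of an ordered pair of discs with affine functions $\Theta$ and $\Theta'$, the vector $(\Theta' - \Theta)/2\pi$ is integral. We call it the \textbf{label} of the point.

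\begin{lemma} \label{lem:generators}
Let $i < j$ with $|i|, |j|, |s| \leq N$.
\begin{enumerate}[label=(\roman*)]
\item The complex $CF^*(\Lambda_{i, i+s}, \Lambda_{j, j+s})$ has one generator $q_m$ for each $m \in (j - i) P \cap \Z^d$. It has degree $0$ and label $m$.
\item The sequence $(T, L_{-N}, \ldots, L_0)$ is a configuration as in \ref{F2}. The complex $CF^*(T, L_0)$ has a single generator $e$, of degree $0$ and label $0$. For $1 \leq l \leq N$, the complex $CF^*(T, L_{-l})$ has one generator $q_m^\vee$ for each interior lattice point $m$ of $lP$. It has degree $d$ and label $-m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\eta$ small, the angles \eqref{eq:angle} are distinct and in the stated order. Hence all intersections occur in the region $g < t_1 - 4$, where the discs are affine. Since $\ell_a(y) = (1 - \langle a, x \rangle / t)/n$, this region contains $P$ and lies in $\{\ell_a > -2\eta/n \textnormal{ for all } a\}$.

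In case (i), an intersection is a point with $(j - i) y \in \Z^d$. Then $(j - i) \ell_a(y)$ is an integer, so $y$ is in the region exactly when $y \in P$. For $T$ and $L_{-l}$, the condition is that $m = (l - \delta) y + \delta y_0$ be integral. If $l \geq 1$, then
\begin{align*}
l \, \ell_a(m / l) = (l - \delta) \ell_a(y) + \delta / n
\end{align*}
is an integer. When it is positive, $\ell_a(y) > 0$. Otherwise $\ell_a(y) \leq -\delta/(nl)$, which excludes $y$ from the region. If $l = 0$, then $\langle a, m \rangle = \delta / n - \delta \ell_a(y) < 1$ for all $a$, and this forces $m = 0$. Finally, two affine graphs with $\epsilon < \epsilon'$ meet with index $0$ in this order and with index $d$ in the opposite order \cite[Section~13c]{seidel}.
\end{proof}

We give the discs the spin structures defined by the coordinates $x$. We trivialize the orientation lines of the generators in a way which is invariant under translations and continuous in $s$. Every polygon passes through the open set $\{g < t_1 - 3\} \subset \TT$ containing its corners, so regularity can be achieved by perturbing the complex structure only there.

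\begin{lemma} \label{lem:filtration}
Let $u$ be a polygon with input labels $m_1, \ldots, m_l$ and output label $m_0$. Then $\nu(m_0) \geq \nu(m_1 + \cdots + m_l)$. Equality holds if and only if $u$ lies in $\TT$, and in that case $m_0 = m_1 + \cdots + m_l$.
\end{lemma}

\begin{proof}
Lifting the boundary of $u$ to the universal cover of $\TT$ shows that its class is $m_0 - \sum m_i$. The function $f \circ u$ is holomorphic near its zeros, so $\nu(m_0 - \sum m_i)$ is the number of these zeros. If there are none, the boundary is contractible in $\TT$.
\end{proof}

Thus all operations are filtered by $\nu$, and their \textbf{leading parts} count polygons in $\TT$. The same argument applies to the continuation maps for changes of the complex structure, and for isotopies which vary $s$ and $b$ in Lemma~\ref{lem:generators}(i). The intersections stay transverse during these isotopies and are distinguished by their labels, so the leading part of such a map takes $q_m$ to $q_m$.

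\subsection{The leading order} \label{sec:leading}
Let $\cV$ be the set of vertices of $P$ and assume $N \geq |\cV|$. Given commuting elements $r_v$ of degree one, indexed by $v \in \cV$, we have the Koszul twisted complex
\begin{align*}
K = \bigoplus_{l = 0}^{|\cV|} \bigwedge\nolimits^{l} \C^{\cV} \otimes L_{-l}[l],
\end{align*}
whose differential is contraction with $(r_v)$. For $\sigma \subset \cV$, we give the generator $[\sigma] \otimes q_m^\vee$ of the complex $\hom(T, K)$ the label $\sum_{v \in \sigma} v - m$.

\begin{proposition} \label{prop:leading}
The leading parts of the operations have the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $q_{m'} q_m = \pm q_{m + m'}$. For $v \in \cV$ and $q_m^\vee \in CF^*(T, L_{-l})$, the product $q_v q_m^\vee$ is $\pm q^\vee_{m - v}$ if $m - v$ is an interior point of $(l-1)P$, and is zero otherwise. The signs do not depend on the labels.
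\item Let $K$ be the Koszul complex on the $q_v$. Then $e$ is the differential of an element of $\hom(T, K)$ of label $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first remove the collars. Extend the discs to complete graphs over $\R^d$, keeping only the generators of Lemma~\ref{lem:generators}. Polygons in $\TT$ with these corners stay in $\{g \leq t_1 + 3\}$. Otherwise, at a maximum of $g$, a supporting linear function of $x$ would also be maximal. That function is the real part of a holomorphic function whose nearby boundary values lie on a non-vertical line, contradicting the open mapping theorem. By \eqref{eq:angle} and the argument of Section~\ref{sec:FS}, such polygons do not enter the collars, so the extension adds no polygons.

Now scale $\chi$ down to zero. The graphs remain disjoint over $|g - t_1| \leq 4$, by \eqref{eq:angle}, and the same maximum principle holds throughout. We obtain an $A_\infty$-isomorphism, preserving labels and with the identity as linear term, to the category of the affine graphs. Both assertions are invariant under it. For affine graphs, a polygon lies over the convex hull of its corners. Hence we must count all polygons in the cover $\C^d$ with the given corners.

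We use the standard complex structure. The $i$-th side of a polygon $w$ satisfies
\begin{align} \label{eq:RH}
\Im \big( (1 + i \epsilon_i) w \big) = \beta_i
\end{align}
for some $\beta_i \in \R^d$, where in $1 + i\epsilon_i$ the first $i$ is the imaginary unit. On a fixed domain, this is a sum of $d$ copies of one scalar boundary value problem. The scalar operator is injective, because a solution of the homogeneous problem has zero area. Its cokernel has dimension $(\sum \deg(\textnormal{inputs}) - \deg(\textnormal{output}))/d$.

For the triangles in (i), the operator is therefore invertible, and there is exactly one triangle for every choice of the $\beta_i$. It is regular, and its sign depends continuously on the $\beta_i$, so is constant. There are no non-constant strips to break off. The triangle contributes exactly when its output is one of our generators. This proves (i).

Next consider a polygon with sides on $T, L_{-d-1}, \ldots, L_0$, with inputs $q_m^\vee, q_{v_{d+1}}, \ldots, q_{v_1}$ in this order, and with output $e$. The scalar cokernel has dimension one. Write $(\epsilon_*, \beta_*)$ for the data of $T$ and $(\epsilon_l, \beta_l)$ for those of $L_{-l}$, so that $\epsilon_{d+1} < \cdots < \epsilon_1 < \epsilon_* < \epsilon_0$. By the Schwarz-Christoffel formula, the domain has a conformal map $F$, unique up to translation, onto a convex polygon with consecutive side vectors
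\begin{align*}
-(1 + i \epsilon_*), \quad s_{d+1} (1 + i \epsilon_{d+1}), \quad \ldots, \quad s_0 (1 + i \epsilon_0), \qquad s_l > 0.
\end{align*}
By the Riemann mapping theorem, this gives a smooth bijection from the moduli space of domains to the set of positive $(s_l)$ with $\sum s_l = 1$ and $\sum s_l \epsilon_l = \epsilon_*$. If $w$ solves \eqref{eq:RH}, then
\begin{align*}
0 = \Im \oint w \, dF = \sum_l s_l \beta_l - \beta_* .
\end{align*}
As the scalar cokernel has dimension one, this condition is also sufficient. So a polygon exists if and only if $(\epsilon_*, \beta_*)$ is a convex combination, with positive coefficients, of the $d + 2$ points $(\epsilon_l, \beta_l) \in \R^{d+1}$.

For generic translations $b$ these points are affinely independent, so the polygon is unique, and it is regular by Sard's theorem. A broken polygon would have a component with one input of degree $d$, output of degree zero, and fewer sides. It would express $(\epsilon_*, \beta_*)$ in terms of fewer points, which is excluded by genericity. Hence the count is unchanged by a small perturbation of the complex structure.

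We make the condition explicit, ignoring $b$ for the moment. By \eqref{eq:ycoord}, the side on $T$ lifts to $\theta / 2\pi = -\delta y + \delta y_0$, and the side on $L_{-l}$ lifts to $\theta / 2\pi = -l y + v_1 + \cdots + v_l$. Put $\lambda_l = (s_l + \cdots + s_{d+1})/\delta$. The condition becomes
\begin{align} \label{eq:barycentric}
y_0 = \sum_{l = 1}^{d+1} \lambda_l v_l, \qquad \sum_{l=1}^{d+1} \lambda_l = 1, \qquad \lambda_1 > \cdots > \lambda_{d+1} > 0,
\end{align}
since $s_0 = 1 - \delta \lambda_1$ is automatically positive. Translating $T$ replaces $y_0$ by a generic nearby point. We take the other translations to be much smaller, so that they do not affect whether \eqref{eq:barycentric} can be solved.

Choose a triangulation of $P$ with vertices in $\cV$, orient its maximal simplices $\sigma$ coherently, and set
\begin{align*}
Z_0 = \sum_\sigma [\sigma] \otimes q^\vee_{m(\sigma)}, \qquad m(\sigma) = \sum_{v \in \sigma} v .
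\end{align*}
This element has label $0$. For degree reasons, only the operations of arity $2$ and $d + 2$ contribute to its differential. By (i), the first gives a sum over the facets of the simplices. Interior facets cancel in pairs, and facets in $\partial P$ contribute zero. The second gives a sum over all $\sigma$ and all orderings of their vertices. Exactly one simplex contains the generic point $y_0$, and exactly one ordering satisfies \eqref{eq:barycentric}. So the differential of $Z_0$ is $\pm e$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Amodel}} \label{sec:proof}
By \ref{F2}, \ref{F3} and Lemma~\ref{lem:generators}, for $1 \leq j \leq N$ the space $R_j$ is identified with $CF^0(\Lambda_{0,s}, \Lambda_{j, j+s})$. The identifications for different $s$ are related by continuation. The product is that of the triple $(L_0, L_i, L_{i+j})$, where $\zeta^i$ identifies $(\Lambda_{0,i}, \Lambda_{j, i+j})$ with $(L_i, L_{i+j})$. All these maps are filtered. By Proposition~\ref{prop:leading}(i), after a change of signs depending only on the degree, we have
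\begin{align} \label{eq:product}
q_{m'} \, q_m = q_{m + m'} + \sum_{\nu(m'') > \nu(m + m')} C_{m''} \, q_{m''}
\end{align}
in degrees at most $N$, for some constants $C_{m''}$. As $N$ is arbitrary, $R$ is a domain lying in cohomological degree zero, with the same Hilbert function as $R_P$.

\begin{claim} \label{claim1}
The ring $R$ is commutative.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim1}]
By \eqref{eq:symmetries}, the anti-symplectic involution $\zeta^j \kappa$ takes the pair $(\Lambda_{0,s}, \Lambda_{j,j+s})$, after reversing its order, to the pair with $s$ replaced by $-j-s$. It commutes with continuation and so defines an automorphism $\kappa_j$ of the vector space $R_j$, with $\kappa_j^2 = \pm 1$. Since $\kappa \zeta = \zeta^{-1} \kappa$, we have
\begin{align} \label{eq:anti}
\kappa_{i + j}(r r') = \pm \kappa_j(r') \kappa_i(r), \qquad r \in R_i, \ r' \in R_j,
\end{align}
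with a sign depending only on $i$ and $j$.

Take $s = -j/2$. Then $\zeta^j \kappa$ exchanges the two discs and preserves $x$, so it fixes every intersection point. It is an affine map which respects the framings, so it acts by the same sign on all of the orientation lines. The map $\kappa_j$ is the composition of this action with a continuation map for the complex structure. The latter is filtered with the identity as its leading part. Thus $\pm \kappa_j$ is unipotent and of finite order, and so is the identity. Now \eqref{eq:anti} gives $r r' = \pm r' r$, with a sign depending only on the degrees. Taking $r$ and $r'$ to be powers of one non-zero element of $R_1$ shows that the sign is $+1$.
\end{proof}

Fix $N \geq |\cV|$ so large that $R_P$ is generated and presented in degrees at most $N$. Applying \eqref{eq:product} with larger values of $N$ shows that $R$ is generated in degrees at most $N$. It is therefore generated by the elements $q_m$ corresponding to monomial generators of $R_P$. Give $q_m$ the weight $\nu(m)$. By \eqref{eq:product}, the initial ideal of the ideal of relations contains the toric ideal, and the two are equal because the Hilbert functions agree. This is the required flat degeneration. It follows that $R$ is normal and Gorenstein with canonical module $R(-n)$, which proves (i). It also follows that the elements $r_v = q_v \in R_1$, for $v \in \cV$, generate an ideal of finite codimension, since this holds in $R_P$.

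\begin{claim} \label{claim2}
The object $L_0$ lies in the thick subcategory generated by the $L_i$ with $i < 0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim2}]
By Claim~\ref{claim1} we may form the Koszul complex $K$ on the $r_v$ in the directed category of $(T, L_{-N}, \ldots, L_0)$. The complex $\hom(T, K)$ is filtered by $\nu$, and its leading part is the complex of Proposition~\ref{prop:leading}(ii). Consider the quotient
\begin{align*}
\cC_\bullet = \hom(T, K) / \C e, \qquad \cC_l = \bigwedge\nolimits^l \C^{\cV} \otimes CF^d(T, L_{-l}) \quad (l \geq 1).
\end{align*}
By Proposition~\ref{prop:leading}(i), its leading part is dual to the degree zero part of the Koszul cochain complex of $\omega_P$ with respect to the vertex monomials. The module $\omega_P$ is Cohen-Macaulay of dimension $d + 1$, and these monomials generate an ideal of finite codimension. So the leading part of $\cC_\bullet$ is exact at $\cC_d$.

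Let $Z_0 \in \cC_{d+1}$ be an element of label $0$ whose differential has leading part $e$. By this exactness, we can add to $Z_0$ successive terms with $\nu > 0$ to obtain a cycle $Z$ of $\cC_\bullet$. The added terms cannot contribute to $e$, which has label $0$, by Lemma~\ref{lem:filtration}. Hence the differential of $Z$ in $\hom(T,K)$ is exactly $e$.

Under \ref{F2}, $e$ is an isomorphism from $T$ to $L_0$. We conclude that the inclusion $L_0 \to K$ is zero in $\cF(W)$. So $L_0$ is a direct summand of a shift of $K / L_0$, which is a twisted complex of the $L_{-l}$ with $l \geq 1$.
\end{proof}

Applying $\tau^j$ to Claim~\ref{claim2} verifies the hypothesis of Proposition~\ref{prop:recognition}. Since $\zeta^n = 1$, the functor $\tau^n$ drags the ends once around the circle. By \ref{F1}, $\mathbb{S}$ therefore permutes the $L_j$ up to shift. The rank of $K_0(\cF(W))$ is the number of critical points. Parts (ii) and (iii) now follow from Proposition~\ref{prop:recognition}. \qed

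\subsection{Proof of Theorem~\ref{thm:grass}} \label{sec:grass}
Now let $W = W_{k,n}$ and $d = k(n-k)$. Embed $U$ in affine space by the degree $n$ monomials in the Pl\"ucker coordinates, divided by $\prod p_s$ and scaled so that
\begin{align*}
\psi = \|p\|^{2n} \Big/ \prod_s |p_s|^2 .
\end{align*}
Let $\xi(w_1, \ldots, w_n) = (w_2, \ldots, w_n, (-1)^{k-1} w_1)$ be the cyclic shift. It permutes the $p_s$ cyclically and preserves $W$ and $\psi$. Karp showed that the critical points of $W$ are the $\xi$-invariant subspaces \cite{karp}. We need a quantitative form of this. The vector fields used below come from the standard Poisson structure on the Grassmannian \cite{gsv}.

\begin{proposition} \label{prop:tame}
The potential $W_{k,n}$ is tame. Its critical points are $\xi$-invariant subspaces, and there are at most $\binom{n}{k}$ of them.
\end{proposition}

\begin{proof}
Let $V \subset \C^n$ be a point of $U$. The cotangent space at $V$ consists of the matrices $A$ with $\operatorname{im} A \subset V \subset \ker A$. Given such a matrix, let $B$ be its strictly lower triangular part. We regard $B$ as a tangent vector at $V$, and claim that
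\begin{align} \label{eq:dW}
dW(B) = \tr(\xi A), \qquad |\partial \log \psi (B)| \leq C \|A\|,
\end{align}
with $C$ independent of $V$.

Let $I = \{a, \ldots, b\}$ be an interval of size $k$ with $b < n$. Let $\Pi_I$ be the projection to $V$ along the span of the basis vectors not in $I$. By Cramer's rule, the summand of $W$ with denominator $p_I$ is the entry $(\Pi_I)_{b+1, b}$. Under the infinitesimal action of $B$, the derivative of $\Pi_I$ is $(1 - \Pi_I) B \Pi_I$, and that of $\log p_I$ is $\tr(B \Pi_I)$.

Let $\alpha$ be row $b+1$ of $1 - \Pi_I$ and let $\beta$ be column $b$ of $\Pi_I$. Then $\alpha A = 0$, the support of $\alpha$ lies in $\{a, \ldots, b+1\}$, and $\alpha_{b+1} = 1$. Also $\beta_b = 1$, and $\beta_j = 0$ for $a \leq j < b$. The derivative of our summand is therefore
\begin{align*}
\sum_j \beta_j \sum_{i > j} \alpha_i A_{ij} = A_{b+1, b},
\end{align*}
because the inner sum vanishes for $j < a$ and for $j > b$. Similarly, since $\Pi_I A = A$,
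\begin{align*}
\tr(B \Pi_I) = \sum_{j < a} \sum_{i \in I} (\Pi_I)_{ji} A_{ij} = \sum_{j < a} A_{jj}.
\end{align*}
The other summands are brought to this form by conjugating with a power of $\xi$. This rotates the order of the basis and replaces $B$ by $B + [D, A]$, where $D$ is a diagonal projection. The commutator preserves $V$. So it does not change the tangent vector, and it changes the derivative of $\log p_I$ by its trace on $V$, which is $O(\|A\|)$. Summing over all intervals gives \eqref{eq:dW}.

The functions $\tr(\xi A)$, for local holomorphic one-forms $A$, generate the ideal of the zero scheme of the vector field $\xi$ on $\Gr(k,n)$. The eigenvalues of $\xi$ are distinct, so this scheme is reduced and consists of the $\binom{n}{k}$ invariant subspaces. By \eqref{eq:dW} it contains the critical scheme of $W$. In particular, the critical points are non-degenerate.

Finally, take $A = \Pi \xi^* (1 - \Pi)$, where $\Pi$ is the orthogonal projection to $V$. Then $dW(B) = \|(1 - \Pi) \xi \Pi\|^2$. This is a continuous function on $\Gr(k,n)$ which vanishes only at the invariant subspaces. These lie in $U$, since their consecutive minors are non-zero multiples of Vandermonde determinants. So $dW(B)$ is bounded below outside a compact subset of $U$. The metric defined by $\psi$ is $\psi \cdot (n g_{FS} + |\partial \log \psi|^2)$, where $g_{FS}$ is the Fubini-Study metric. By \eqref{eq:dW}, we have $\|B\|^2 = O(\psi)$ in this metric. Hence $\psi \|dW\|^2$ is bounded below outside a compact set.
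\end{proof}

We next describe the torus. For $0 \leq i \leq n - k$ and $0 \leq j \leq k$, let $\Delta_{ij}$ be the Pl\"ucker coordinate indexed by $\{1, \ldots, k - j\} \cup \{k - j + i + 1, \ldots, k + i\}$, divided by $p_0$. Put $f = \prod \Delta_{ij}$ and $z_{ij} = \Delta_{ij} / \Delta_{i-1, j-1}$ for $i, j \geq 1$.

On the affine space $\{p_0 \neq 0\}$, with suitably indexed matrix coordinates $Y_{ij}$, the function $\Delta_{ij}$ is $\pm Y_{ij} \Delta_{i-1,j-1}$ plus a polynomial in the other $Y_{i'j'}$ with $i' \leq i$ and $j' \leq j$. It follows that the $z_{ij}$ identify $\{f \neq 0\}$ with a torus. It also follows that $\bigwedge dz_{ij}/z_{ij} = \pm \bigwedge dY_{ij} / \prod_s (p_s/p_0)$, which extends to a volume form $\Omega$ on $U$. On this torus, $W$ is the potential of Eguchi, Hori and Xiong \cite{ehx}; see \cite[Section~6]{mr} and \cite{rw}. Explicitly,
\begin{align*}
W = z_{11} + \sum_{i \geq 2} \frac{z_{ij}}{z_{i-1,j}} + \sum_{j \geq 2} \frac{z_{ij}}{z_{i,j-1}} + \frac{1}{z_{n-k,k}}.
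\end{align*}
Take $\gamma_{ij} = i + j - 1$. Then $\zeta$ is the action of the diagonal matrix with entries $e^{2 \pi i s / n}$, $1 \leq s \leq n$. The polytope $P$ consists of the arrays $(y_{ij})$ with entries in $[0,1]$ which are weakly increasing in both indices. Its vertices are its lattice points, and by taking level sets one sees that every lattice point of $jP$ is a sum of $j$ vertices. Thus $W$ is positive of index $n$. By Theorem~\ref{thm:Amodel} and \eqref{eq:product}, $R$ is a commutative domain of dimension $d + 1$, generated by $R_1$.

The units $p_s / p_{s-1}$ on $U$ define a further grading of $R$. Discs are simply connected, so we may choose branches of the arguments of these units on them. An intersection point then has a \textbf{weight} in $\Z^n$, given by the differences of the branches. Polygons and continuation maps respect weights, because the units have no zeros. So this grading is multiplicative and independent of the K\"ahler potential.

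For $1 \leq s \leq n - 1$, the function $p_s / p_0$ is the product of the $z_{ij}$ on the diagonal $i - j + k = s$. The weight of $q_m$ therefore records the successive differences of the diagonal sums of $m$. Vertices $v_I$ of $P$ correspond to $k$-subsets $I$ by the usual bijection with lattice paths, under which the $s$-th diagonal sum of $v_I$ is $|I \cap \{1, \ldots, s\}|$ plus a constant depending only on $s$. So $R_1$ has a basis $r_I = q_{v_I}$, and the weight of $r_I$ is the indicator vector of $I$, up to a common translation.

The shift $\xi$ commutes with $\zeta$, preserves $W$ and $\psi$, and preserves $\Omega$ up to sign. By Proposition~\ref{prop:tame} it fixes the critical points, so it preserves the thimble $L_0$. It therefore acts on $R$, rotating the weights. In particular, it takes each $r_I$ to a non-zero multiple of the generator indexed by the cyclic shift of $I$.

We can now verify the hypothesis of Theorem~\ref{thm:Bmodel}. Let $a < b < c < e$ lie outside $S$. Along each diagonal, $v_I$ is a string of zeros followed by a string of ones. Hence $v_I + v_J$ determines, and is determined by, the unordered pairs
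\begin{align*}
\big\{ |I \cap \{1, \ldots, s\}|, \ |J \cap \{1, \ldots, s\}| \big\}, \qquad 1 \leq s \leq n - 1.
\end{align*}
Comparing these pairs, which for our three products differ only when $b \leq s < c$, gives
\begin{align*}
v_{Sac} + v_{Sbe} = v_{Sae} + v_{Sbc} \neq v_{Sab} + v_{Sce}.
\end{align*}
These are the only lattice points of $2P$ of their weight. So the three products \eqref{eq:three} lie in a two-dimensional weight space of $R_2$. By \eqref{eq:product}, the leading term of $r_{Sab} r_{Sce}$ differs from those of the other two products, so it is proportional to neither.

Now apply the power of $\xi$ which takes $b$ to $1$. The order of the four indices becomes $b < c < e < a$, and the same argument shows that $r_{Sbc} r_{Sae}$ is not proportional to $r_{Sac} r_{Sbe}$. Three pairwise independent vectors in a plane satisfy a relation with three non-zero coefficients. By Theorem~\ref{thm:Bmodel}, $R$ is the homogeneous coordinate ring of $\Gr(k,n)$.

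Thus $X = \Gr(k,n)$ is smooth and $\rk K_0(X) = \binom{n}{k}$. By Proposition~\ref{prop:tame} and Theorem~\ref{thm:Amodel}(iii), we have $\cF(W_{k,n}) \cong D^b(\Gr(k,n))$. \qed

\begin{example}
For $\Gr(2,4)$, the complement of the torus in $U$ is the divisor $\{p_{13} = 0\}$. In the coordinates $(y_{11}, y_{12}, y_{21}, y_{22})$, the products $r_{13} r_{24}$ and $r_{14} r_{23}$ have leading label $(0,1,1,2)$, while $r_{12} r_{34}$ has leading label $(1,1,1,1)$. The triangles in the torus give only the binomial relation of a singular quadric. The third term of the Pl\"ucker relation comes from triangles which meet $\{p_{13} = 0\}$ once.
\end{example}

\end{document}
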